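# No sample size enlargement for Wasserstein distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d>2p$, the minimax risk of estimating $W_p(\mu,\nu)$ on $[0,1]^d$ from $n$ samples is known to lie between $(n\log n)^{-1/d}$ and $n^{-1/d}$. For total variation and entropy, optimal estimators do gain such a logarithm. We prove that this does not happen for Wasserstein distances: the risk is at least $c\,n^{-1/d}(\log\log n)^{-80}$, even when $\nu$ is known. Hence no estimator improves on the plug-in rate by any power of $\log n$. We prove the analogous statement for the cost $W_p^p$.

## 1. Introduction

For a functional $F$ of two probability measures on $[0,1]^d$, let
$$R_n(F)=\inf_{\hat F}\sup_{\mu,\nu}\mathbb E|\hat F-F(\mu,\nu)|,$$
where $\hat F$ uses $n$ independent observations from each measure. Let $W_p$ be the Wasserstein distance for the Euclidean norm, and put $\bar p=\min(p,2)$.

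**Previous results.** For $d>2p$,
$$(n\log n)^{-1/d}\lesssim R_n(W_p)\lesssim n^{-1/d}.$$
The plug-in estimator attains the upper bound (Fournier and Guillin [6]). The lower bound is due to Niles-Weed and Rigollet [15]. Liang [13] independently proved a slightly weaker one for $p=1$.

For the cost, when $d>2\bar p$,
$$(n\log n)^{-\bar p/d}\lesssim R_n(W_p^p)\lesssim n^{-\bar p/d};$$
see Manole and Niles-Weed [14], and also [4, 7] for the upper bound. The same logarithmic gap remains in the November 2026 work of Kato and Wang [10].

The logarithm comes from a reduction to estimating total variation. In that problem it is real: bias correction makes $n$ observations as useful as $n\log n$ observations are for the plug-in estimator [8]. This is called *sample size enlargement*. Niles-Weed and Rigollet call closing the gap for $W_p$ "an interesting and fundamental question".

**Theorem.** Let $p\ge1$. There are $c>0$ and $n_0$, depending only on $d$ and $p$, such that the following hold for $n\ge n_0$.

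(a) If $d>2p$, then $R_n(W_p)\ge c\,n^{-1/d}(\log\log n)^{-80}$.

(b) If $d>2\bar p$, then $R_n(W_p^p)\ge c\,n^{-\bar p/d}(\log\log n)^{-80}$.

Both bounds hold even when $\nu$ is a known measure depending only on $n,d,p$.

Thus $(n\log n)^{-1/d}$ is not the minimax rate, and the exponent of $\log n$ is zero in both problems:
$$R_n(W_p)=n^{-1/d}(\log n)^{o(1)},\qquad R_n(W_p^p)=n^{-\bar p/d}(\log n)^{o(1)}.$$
We do not determine whether a $\log\log n$ factor is necessary. The exponent 80 is not optimized, and the improvement is asymptotic.

**Method.** Koltchinskii and Zhilova [11] reduce bias using the noise operator $\mathcal Tg(x)=\mathbb Eg(x+\xi)$ and the bias operator $\mathcal B=\mathcal T-\mathcal I$. Signed combinations of bootstrap steps cancel the low-order terms, and iteration leaves only a high power of a small quantity.

A similar cancellation appears below, for priors instead of estimators. The proof has three parts.

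1. One bias-corrected noise step gives two priors with equal low-order moments. Its bias is of second order in the noise, while its displacement is of first order. A matching problem turns this difference into a constant gap (Section 2).
2. Networks allow the cancellation to be iterated across scales (Sections 3 and 4). Each round loses a constant factor of signal and reduces the statistical distance from $e^{-\lambda}$ to $e^{-\lambda^{1+c}}$. So $O(\log\log\log n)$ rounds suffice.
3. The resulting network is realized exactly as a Euclidean transport problem (Section 5).

Moment-matching priors go back to [12, 3]. The graph in Lemma 2 is in the spirit of the hidden induced matchings of [5]. Related amplification ideas appear in work on bounded indistinguishability [2] and on lower bounds for matching size [9, 1].

We write $\lg=\log_2$ and $\mathrm{TV}(P,Q)=\sup_A|P(A)-Q(A)|$. Constants $c,C$ depend only on $d$ and $p$.

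## 2. Priors from a bias-corrected noise step

**Lemma 1.** Let $D\ge1$ be an integer and $0<\theta\le1$. There are probability measures $\gamma_0,\gamma_1$ on $[-\pi,\pi]$ that agree on all trigonometric polynomials of degree at most $D$ and satisfy
$$\int|\omega|\,d\gamma_0\le4\pi D^{3/2}\theta^2,\qquad \gamma_1(\{\pm\theta\})\ge1-2D^{5/2}\theta^2 .$$

*Proof.* For noise uniform on $\{\pm\theta\}$, the operator $\mathcal B$ has Fourier multiplier $\cos l\theta-1$. Truncate it by setting
$$a_l=\min\{1,(2-|l|/D)_+\}\,(\cos l\theta-1),\qquad \beta(d\omega)=\frac1{2\pi}\sum_la_le^{il\omega}\,d\omega .$$
Then $\beta=\beta^+-\beta^-$ is a real signed measure of total mass zero. For $g$ of degree at most $D$ we have the exact bias correction
$$\mathcal Tg(0)-\int g\,d\beta=g(0).$$
Let $b$ be the common mass of $\beta^+$ and $\beta^-$. The measures
$$\gamma_0=\frac{\delta_0+\beta^+}{1+b},\qquad \gamma_1=\frac{\frac12(\delta_\theta+\delta_{-\theta})+\beta^-}{1+b}$$
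therefore agree on all such $g$.

We have $|a_l|\le2D^2\theta^2$ and $|a_{l+1}-a_l|\le4D\theta^2$, and each of these sequences has at most $4D$ nonzero terms. By Cauchy–Schwarz and Parseval, $2b\le(\sum a_l^2)^{1/2}\le4D^{5/2}\theta^2$. Since $|\omega|\le\frac\pi2|1-e^{i\omega}|$, the same argument gives
$$\int|\omega|\,d|\beta|\le\frac\pi2\Big(\sum_l(a_{l+1}-a_l)^2\Big)^{1/2}\le4\pi D^{3/2}\theta^2.\qquad\blacksquare$$

For a bipartite graph with sides $X,Y$ and $\sigma\in\{0,1\}^{X\cup Y}$, let $\operatorname{mat}(\sigma)$ be the maximum size of a matching among the vertices with $\sigma_v=1$.

**Lemma 2.** For every sufficiently large integer $K$ there are a bipartite graph with $|X|=|Y|=k\le2^{K^{12}}$ and laws $\mathsf P_0,\mathsf P_1$ for $\sigma$ such that:

1. $\mathbb E_0\prod_{v\in S}\sigma_v=\mathbb E_1\prod_{v\in S}\sigma_v$ whenever $|S|\le K$;
2. $\mathbb E_1\operatorname{mat}(\sigma)-\mathbb E_0\operatorname{mat}(\sigma)\ge k/10$.

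*Proof.* Put $b=K^6$, $N=K^{11}$, $D=2bK$ and $\theta=\pi/N$. For $i\in\mathbb Z$ let $w(i)=(\min(i,2b-i)_+)^2$. Then $W:=\sum_iw(i)=(2b^3+b)/3$.

Each of $X$ and $Y$ contains $w(x):=\prod_iw(x_i)$ vertices at each point $x\in\mathbb Z^{2N}$. So $k=W^{2N}$ and $\lg k\le36K^{11}\lg K\le K^{12}$. Join $x\in X$ to $y\in Y$ when $\|x-y\|_\infty\le1$.

To define $\mathsf P_\tau$, draw $\omega\sim\gamma_\tau^{\otimes2N}$ and an independent uniform phase $\phi$, and set $f(x)=\cos(\phi+\langle\omega,x\rangle)$. Given $f$, the bits are independent, with means $(1+f(x))/2$ on $X$ and $(1-f(y))/2$ on $Y$. A product of at most $K$ such means has degree at most $D$ in each $\omega_i$. This proves (1).

*Upper bound under $\mathsf P_0$.* The nonnegative weights
$$c_x=\frac{1-f(x)}2,\qquad c_y=\frac{1+f(y)+\|\omega\|_1}2$$
satisfy $c_x+c_y\ge1$ on every edge. Hence $\operatorname{mat}(\sigma)\le\sum_v\sigma_vc_v$. Averaging over $\phi$ gives
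$$\mathbb E_0\operatorname{mat}(\sigma)\le\frac k4\big(1+\mathbb E_0\|\omega\|_1\big)=\Big(\frac14+O(K^{-1/2})\Big)k,$$
because $ND^{3/2}\theta^2=O(K^{-1/2})$.

*Lower bound under $\mathsf P_1$.* We have $D^{5/2}\theta^2=o(1)$. By Markov's inequality, with probability $1-o(1)$ at least $N$ coordinates satisfy $|\omega_i|=\theta$. On this event put $v_i=\operatorname{sign}\omega_i$ on the first $N$ of them and $v_i=0$ elsewhere. Then $\langle\omega,v\rangle=\pi$, so $f(x+v)=-f(x)$.

The Hellinger affinity between the one-dimensional law $w/W$ and its unit shift is
$$1-\frac1{2W}\sum_i\big(\sqrt{w(i+1)}-\sqrt{w(i)}\big)^2=1-\frac bW .$$
So the total variation distance between the product law and its shift by $v$ is at most
$$\big(1-(1-b/W)^{2N}\big)^{1/2}\le(3/K)^{1/2}.$$
Pairing vertices at $x$ with vertices at $x+v$ therefore gives $\sum_x\min(w(x),w(x+v))=(1-o(1))k$ disjoint edges.

These edges depend only on $\omega$. Given $\omega$, each has both bits equal to 1 with probability $\mathbb E_\phi(1+f(x))^2/4=3/8$. Thus $\mathbb E_1\operatorname{mat}(\sigma)\ge(3/8-o(1))k$, and (2) follows. ∎

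**Lemma 3.** Let $\mathsf P_0,\mathsf P_1$ be as in Lemma 2. If $\mathrm{TV}(Q_0,Q_1)\le\varepsilon$ and $4k\varepsilon\le1/2$, then
$$\mathrm{TV}\Big(\mathbb E_0\bigotimes_vQ_{\sigma_v},\ \mathbb E_1\bigotimes_vQ_{\sigma_v}\Big)\le(4k\varepsilon)^{K+1}.$$

*Proof.* Write $Q_{\sigma_v}=Q_0+\sigma_v(Q_1-Q_0)$ and expand. The terms of order at most $K$ in $Q_1-Q_0$ cancel. The others contribute at most $\frac12\sum_{j>K}(2k)^j(2\varepsilon)^j$. ∎

## 3. Networks

A *network* is a finite connected multigraph with terminals $s\ne t$. Each edge $e$ has an orientation $e^-\to e^+$, a length $\ell_e>0$ and a *charge* $z_e\in\mathbb R$. Let $\operatorname{dist}$ be the path metric, ignoring orientations. The *range* of the network is $\operatorname{dist}(s,t)$.

A *flow of value $J$* assigns real currents $j_e$ to the edges, with net outflow $J$ at $s$, $-J$ at $t$, and zero elsewhere. A *potential* is a function $u$ on the vertices whose increments $\nabla u_e=u(e^+)-u(e^-)$ satisfy $|\nabla u_e|\le\ell_e$. A flow and a potential are *tight* if
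$$(z_e-j_e)\nabla u_e=\ell_e|z_e-j_e|\quad\text{for every }e .$$

Define $\Phi(z)=\max_u\sum_ez_e\nabla u_e$, the maximum being over potentials. A circulation $j$ (a flow of value zero) satisfies $\sum_ej_e\nabla u_e=0$ for all $u$. So if a circulation $j$ is tight with $u$, then
$$\Phi(z)=\sum_ez_e\nabla u_e=\sum_e\ell_e|z_e-j_e|.\tag{1}$$

**Definition.** A network of range $U$ is a *pump of strength $J$* if it has a flow $j$ of value $J$, called its *working flow*, with the following property. For every $g\in[-U,U]$, some potential with $u(t)-u(s)=g$ is tight with $j$.

The following facts are immediate.

- A single edge $s\to t$ with charge $z$ is a pump of strength $z$.
- Pumps of equal range placed in parallel form a pump of that range, and their strengths add.
- Pumps of equal strength placed in series form a pump of that strength, and their ranges add.
- Exchanging the terminals changes the sign of the strength.

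In these operations and the next one, every constituent pump keeps its own working flow.

**Lemma 4 (matching).** Take a bipartite graph with sides $X,Y$, and for each vertex $v$ a pump of range $U$ and strength $J_v\ge0$. Add terminals $s,t$. Place the pump of each $x\in X$ from $s$ to $x$, and the pump of each $y\in Y$ from $y$ to $t$. Add the following uncharged edges of length $U$:

- a *shunt* parallel to each pump;
- an edge $x\to y$ for each edge $xy$ of the graph;
- an edge $s\to t$.

The result is a pump of range $U$ and strength
$$F=\max\Big\{\sum_ef_e:\ f\ge0,\ \sum_{e\ni v}f_e\le J_v\text{ for all }v\Big\}.$$

*Proof.* The range is clearly $U$. Let $f$ be optimal and let $\mathcal C$ be a vertex cover of minimum $J$-weight. By max-flow min-cut, $\sum_ef_e=\sum_{v\in\mathcal C}J_v$. Consequently every vertex of $\mathcal C$ is saturated, and every edge with $f_e>0$ has exactly one endpoint in $\mathcal C$.

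Send $f_e$ along each graph edge, $\sum_{e\ni v}f_e-J_v$ along the shunt of $v$, and nothing along $s\to t$. Together with the working flows, this is a flow of value $F$.

Given $|g|\le U$, set $u(s)=0$, $u(t)=g$ and
$$u(x)=\begin{cases}g,&x\in\mathcal C,\\U,&x\notin\mathcal C,\end{cases}\qquad u(y)=\begin{cases}0,&y\in\mathcal C,\\g-U,&y\notin\mathcal C.\end{cases}$$
The increment across the pump and shunt of $v$ is $g$ if $v\in\mathcal C$ and $U$ otherwise. So $u$ extends tightly into each pump. On a shunt, $z-j\ge0$, with strict inequality only if $v\notin\mathcal C$. So the shunts are tight.

On a graph edge the increment is $-U$ if exactly one endpoint is in $\mathcal C$, and $-g$ if both are. Since $z-j=-f_e$ there, these edges are tight too. ∎

**Clipping.** Let $0\le b<a$, and take a pump of range $U$ and strength $F\ge0$. Apply Lemma 4 to a one-edge graph, with a single edge of charge $a$ as the second pump. This adds five edges and gives strength $\min(F,a)$. Exchanging the terminals of a pump of strength $J$ and adding one parallel edge of charge $a$ gives strength $a-J$.

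Using each operation twice produces a pump of range $U$ and strength
$$(a-b)-\min\{a-\min(F,a),\,a-b\}=\begin{cases}0,&F\le b,\\a-b,&F\ge a.\end{cases}\tag{2}$$
This adds twelve edges of length $U$, four of them charged. Their charges do not depend on $F$. Their charges and currents are at most $\max(F,a)$ in absolute value.

## 4. Iterating the cancellation

Fix $1\le p<d/2$, so that $d\ge3$. Let $\alpha=3/4$ if $p=1$, and $\alpha=(3p+1)/4$ if $p>1$. In both cases $\alpha<p$. Choose $0<\kappa\le1/(10d)$ so small that
$$\alpha+d\kappa<p(1-2d\kappa),\qquad \tfrac12+4d\kappa<\alpha,\qquad \tfrac{p+1}2+4d\kappa<\alpha\ \text{ if }p>1.\tag{3}$$
Let $\Lambda_0$ be a power of 2, sufficiently large in terms of $d$ and $p$. Define
$$\lambda_r=\lg\Lambda_r,\qquad q_r=2^{\lfloor\kappa\lambda_r\rfloor},\qquad\Lambda_{r+1}=q_r\Lambda_r .$$

We construct networks $\mathcal N_r$ of range $U_r$. The network $\mathcal N_0$ is a single edge, called a *leaf*, of length $U_0=2^{\lfloor\alpha\lambda_0\rfloor}$.

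Step $r$ builds $\mathcal N_{r+1}$ from a *template*, which is a connected multigraph with at most $q_r^d$ edges. Each template edge is either a *slot*, to be replaced by a copy of $\mathcal N_r$, or a *fixed edge* of length $U_r$ with a known charge. The only unknown is the vector $\xi$ of leaf charges, whose entries lie in $\{0,1\}$.

We also construct priors $\Pi_r^0,\Pi_r^1$ for $\xi$. The *erased observation* reveals each entry of $\xi$ independently with probability $1/\Lambda_0$. Let $\varepsilon_r$ be the total variation distance between its laws under the two priors.

Steps are of two kinds, *plain* and *cancelling*. Let $g_r$ count the cancelling steps before step $r$. We maintain the following properties, for suitable numbers $I_r>0$.

- **(H1)** For $\xi$ in the support of $\Pi_r^\tau$, the network $\mathcal N_r$ is a pump of strength $\tau I_r$.
- **(H2)** $U_r$ is a power of 2, and $\Lambda_r^\alpha/(2q_r^\alpha)\le U_r\le\Lambda_r^\alpha$.
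- **(H3)** $240^{-g_r}(\Lambda_r/\Lambda_0)^d\le U_rI_r\le2^{-g_r}\Lambda_r^d$.
- **(H4)** $\varepsilon_r\le1/\Lambda_r$.

They hold for $r=0$ with $\Pi_0^\tau=\delta_\tau$ and $I_0=1$. Write $q=q_r$. Step $r$ is plain if $q^d\varepsilon_r\le1/\Lambda_{r+1}$, and cancelling otherwise.

### Plain step

Put $U_{r+1}=2^{\lfloor\alpha\lambda_{r+1}\rfloor}$ and $S=U_{r+1}/U_r$. By (H2) and $2\alpha<d$, the number $S$ is a power of 2 with $1\le S\le2q^{2\alpha}\le q^d$.

The template consists of $q^d/S$ parallel chains of $S$ slots each. Under $\Pi_{r+1}^\tau$, the charges in the slots are drawn independently from $\Pi_r^\tau$. Put $I_{r+1}=q^dI_r/S$. Since $\varepsilon_{r+1}\le q^d\varepsilon_r$, all four properties persist.

### Cancelling step

Apply Lemma 2 with $K=\lfloor(\lg q)^{1/12}\rfloor$, so that $k\le q$. Let
$$M=\Big\lfloor\frac{q^d}{6k^2}\Big\rfloor\ge\frac{q^d}{12k^2}\ge\frac q{12},\qquad \mathfrak m=\mathbb E_0\operatorname{mat}(\sigma).$$
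Apply Lemma 4 to $M$ disjoint copies of the graph, using $k$ parallel slots as the pump of each vertex. Then clip with
$$b=kMI_r(\mathfrak m+k/40),\qquad a=kMI_r(\mathfrak m+3k/40).$$
The template has at most $2k^2M+2kM+k^2M+13\le q^d$ edges. Put $U_{r+1}=U_r$ and
$$I_{r+1}=a-b=\frac{k^2MI_r}{20}\in\Big[\frac{q^dI_r}{240},\frac{q^dI_r}{120}\Big].$$
This gives (H3).

To define $\Pi_{r+1}^\tau$, draw $\sigma^1,\dots,\sigma^M$ independently from $\mathsf P_\tau$ and set $F=kI_r\sum_i\operatorname{mat}(\sigma^i)$. Condition on $F\le b$ if $\tau=0$, and on $F\ge a$ if $\tau=1$. By Lemma 2 and Hoeffding's inequality, the excluded event has probability at most $e^{-M/800}$. Then fill the $k$ slots at vertex $v$ of copy $i$ independently from $\Pi_r^{\sigma_v^i}$.

By integrality of bipartite matching, the strength before clipping is $F$. So (2) gives (H1).

Apply Lemma 3 to each copy with $\varepsilon=k\varepsilon_r$, noting that $4k^2\varepsilon_r\le\Lambda_r^{-1/2}$. Since $K\ge c\lambda_r^{1/12}$ and $\Lambda_0$ is large,
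$$\varepsilon_{r+1}\le M\Lambda_r^{-(K+1)/2}+2e^{-M/800}\le2^{-\lambda_r^{14/13}}.\tag{4}$$
This gives (H4), because $\lambda_{r+1}\le2\lambda_r$.

Suppose the next cancelling step is $r'$. The intervening steps are plain, so by (4)
$$\Lambda_{r'+1}^{-1}<q_{r'}^d\varepsilon_{r'}\le\Lambda_{r'+1}^d\,2^{-\lambda_r^{14/13}}.$$
Hence $2(d+1)\lambda_{r'}>\lambda_r^{14/13}$, and therefore
$$\lambda_{r'}\ge\lambda_r^{15/14}.\tag{5}$$
In particular, cancelling steps are never consecutive. So $U_r=2^{\lfloor\alpha\lambda_r\rfloor}$ whenever step $r$ is cancelling, which gives (H2) for $r+1$. This completes the induction.

By (5), $(15/14)^{g_r-1}\le\log\lambda_r$. Since $(15/14)^{80}>240$,
$$240^{g_r}\le240(\log\lambda_r)^{80}.\tag{6}$$

### The final network

Let $\Lambda>\Lambda_0$ be any power of 2. Choose $R$ with $\Lambda_R<\Lambda\le\Lambda_{R+1}$, and redefine $q_R=\Lambda/\Lambda_R$ and $\Lambda_{R+1}=\Lambda$.

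The last template has $q_R^d-1$ slots and one fixed *closing edge*, all from $s$ to $t$. Under the prior $\Pi^\tau$, the slots are filled independently from $\Pi_R^\tau$. Put $I=(q_R^d-1)I_R$. We use two known values for the charge of the closing edge, namely $-\eta I$ with $\eta\in\{0,1\}$. Write $z(\xi,\eta)$ for the full charge vector.

**Proposition 5.** The laws of the erased observation under $\Pi^0$ and $\Pi^1$ are within total variation distance $1/10$. For $\xi$ in the support of $\Pi^\tau$,
$$\Phi(z(\xi,0))-\Phi(z(\xi,1))=(2\tau-1)U_RI,\qquad U_RI\ge\frac{c\Lambda^d}{(\log\log\Lambda)^{80}},\tag{7}$$
and $\Phi(z(\xi,\eta))\le10\Lambda^d$.

Moreover, $z(\xi,\eta)$ admits a tight pair $(j,u)$ with $j$ a circulation, such that in each copy of the template of step $r$, all charges and all currents through slots and fixed edges have absolute value at most
$$\Lambda_r^{d-\alpha+2d\kappa}.\tag{8}$$

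*Proof.* The total variation distance is at most $q_R^d\varepsilon_R\le\Lambda_R^{d\kappa-1}\le1/10$.

The slots of the last template form a pump of strength $\tau I$. Complete its working flow to a circulation by sending $-\tau I$ along the closing edge. On that edge $z-j=(\tau-\eta)I$, so a tight potential exists with $u(t)-u(s)=U_R$ or $-U_R$. By (1),
$$\Phi(z(\xi,\eta))=\Phi_0(\xi)+U_RI|\tau-\eta|,$$
where $\Phi_0(\xi)$ does not depend on $\eta$. Together with (H3) and (6), this proves (7).

Next, $\Phi(z)\le\sum_e\ell_e|z_e|$. The leaves contribute at most $\Lambda^d$ to this sum, and so does the closing edge. The template of step $r$ has at most $(\Lambda/\Lambda_{r+1})^d$ copies. A cancelling template has four charged fixed edges, with charges at most $q_r^dI_r$. By (H3), a cancelling step therefore contributes at most $4\cdot2^{-g_r}\Lambda^d$. These terms sum to at most $8\Lambda^d$.

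Finally, by construction the charges and currents in the template of step $r$ are at most $q_r^dI_r$ in absolute value. By (H2), $U_r\ge\Lambda_r^{\alpha-d\kappa}$, and then (H3) gives (8). ∎

## 5. Realizing the network in Euclidean space

### 5.1 Drawings

A *drawing* of a network in a closed axis-parallel cube consists of finitely many points, called *pins*, and a set of *links*. Each pin is labelled by a vertex. Each link is a segment joining two pins with the same label. The *ball* of a link is the closed ball having that link as a diameter. Let $Z_v$ be the union of the balls with label $v$. We require:

- **(D1)** Every pin belongs to a link, and the pins with a given label are connected by links.
- **(D2)** Each edge $e$ has pins $a_e^-,a_e^+$, labelled $e^-,e^+$, with $a_e^+-a_e^-=(\ell_e^{1/p},0,\dots,0)$.
- **(D3)** All balls lie in the cube, and no ball has a pin in its interior.
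- **(D4)** $|x-y|^p\ge\operatorname{dist}(v,v')$ for all $x\in Z_v$ and $y\in Z_{v'}$.
- **(D5)** The centres of the left and right faces (those orthogonal to the first axis) are pins labelled $s$ and $t$. Each $Z_v$ is at distance at least $\operatorname{dist}(v,s)^{1/p}$ from the left face and at least $\operatorname{dist}(v,t)^{1/p}$ from the right face.

A single edge of length $\ell$ can be drawn in any cube of side greater than $\ell^{1/p}$. Take the segment joining the two face centres, remove its middle part of length $\ell^{1/p}$, and divide each remaining part into any number of equal links.

**Lemma 6.** The final network has a drawing in a cube of side $L\in[\Lambda,2\Lambda]$. Its links can be assigned levels $0,\dots,R$ so that links of level $r$ have length at most $\Lambda_r^{1/2}$, and each copy of the template of step $r$ accounts for at most $Cq_r^{2d}\Lambda_r^{1/2}$ of them.

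*Proof.* We draw $\mathcal N_r$ in a cube of side $L_r\in[\Lambda_r,2\Lambda_r]$, by induction on $r$. Draw the leaf with $L_0=\Lambda_0$ and $2\lceil\Lambda_0^{1/2}\rceil$ links, which we count at level 0.

For step $r$ put
$$q=q_r,\qquad m=\lceil\Lambda_r^{1/2}\rceil,\qquad w=2\lceil m\Lambda_r^{-2d\kappa}\rceil .$$
Use $L_r/(2m)\le\Lambda_r^{1/2}$ as the unit of length. Each slot then has a drawing in a cube of side $2m$. Draw each fixed edge in such a cube too, with $2m$ links. Call all these cubes *children*.

Number the template vertices $1,\dots,V$, where $V\le q^d+1$. Put $P=(V+4)w+2m$, an even integer. Divide $[0,qP]^d$ into $q^d$ cells of side $P$ and give each child its own cell. In the coordinates of that cell, the child occupies $[(V+2)w,P-2w]^d$. All coordinates of its centre equal $o=(V+2)w+m$.

We add three kinds of wires.

1. *Grids.* For each template vertex $v$, let $\Gamma_v$ be the set of points of $[0,qP]^d$ with at least $d-1$ coordinates in $vw+P\mathbb Z$. This is a connected union of segments. Label it $v$.

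2. *Inner leads.* Suppose the left terminal of a child is the template vertex $v$. In cell coordinates, start at $((V+1)w,vw,\dots,vw)\in\Gamma_v$. Move coordinates $2,\dots,d$ to $o$, one at a time. Then move along the first axis to the centre of the child's left face. Label this path $v$. Connect the right terminal to its grid in the same way, starting in the hyperplane $x_1=P-w$.

3. *Outer leads.* The new cube is $[-2w,qP+2w]^d$. From $(0,sw,\dots,sw)\in\Gamma_s$, move to $x_1=-w$, then move the other coordinates to $qP/2$ one at a time, and then move to $x_1=-2w$. Label this path $s$. Connect $\Gamma_t$ to the centre of the right face in the same way.

The new pins are the integer points on the wires, and the new links are their unit segments. These links and those of the fixed edges have level $r$.

*Size.* We have
$$1\le\frac{L_{r+1}}{qL_r}\le1+\frac{(V+8)w}{2m}\le1+20\Lambda_r^{-d\kappa}.$$
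The product of these factors over all $r$ is at most 2 when $\Lambda_0$ is large. So $L_{r+1}\in[\Lambda_{r+1},2\Lambda_{r+1}]$. The number of links of level $r$ is at most $CVq^dP\le Cq^{2d}\Lambda_r^{1/2}$.

*Conditions (D1)–(D3).* The first two are clear, and all balls lie in the new cube. The open ball of a unit lattice segment contains no lattice point, and the new open balls do not meet any child. The old open balls lie in the interiors of the children, which contain no new pins. This proves (D3).

*Separation.* We claim that wires with different labels are at distance at least $w$.

- Points of $\Gamma_v$ and $\Gamma_{v'}$ have a common constrained coordinate, because $2(d-1)>d$. They differ by at least $w$ in that coordinate.
- Take a point of an inner lead labelled $v$, and let $v'\ne v$. Its first coordinate is at distance at least $w$ from $v'w+P\mathbb Z$. Since $d\ge3$, another of its cell coordinates equals $vw$ or $o$, and so has the same property. Hence the point is at distance at least $w$ from $\Gamma_{v'}$.
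- Inner leads stay at distance at least $w$ from the boundary of their cell. The two leads in one cell are at distance at least $2m\ge w$.
- The first segment of an outer lead lies on the periodic extension of its grid, outside the open cells. The rest is at distance at least $w$ from all cells. The two outer leads lie on opposite sides of the cube.

This proves the claim. Also, each child is at distance at least $w$ from all other children, and from all wires except its own two leads.

Passing from wires to balls leaves all these distances at least $w-1\ge w/2$. In the original units this is at least $\frac12\Lambda_r^{1-2d\kappa}$. On the other hand, step $i$ increases the largest network distance to $s$ by at most $q_i^dU_i$. By (3),
$$\operatorname{diam}\mathcal N_{r+1}\le C\Lambda_r^{\alpha+d\kappa}\le\big(\tfrac12\Lambda_r^{1-2d\kappa}\big)^p.\tag{9}$$

*Conditions (D4) and (D5).* By (9), condition (D4) holds for all the separated pairs above. It is trivial for equal labels. For two points in one child it holds by induction, since network distances can only decrease. The remaining case is a point of a child and a ball of one of that child's leads. The ball lies in the closed half-space beyond the corresponding face, so (D5) for the child gives (D4).

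Finally, each $Z_v$ with $v\ne s$ is at distance at least $w$ from the new left face, and likewise for $t$ and the right face. So (9) gives (D5). ∎

### 5.2 The measures

Give the leaves level 0 and the fixed edges of step $r$ level $r$. To each link or edge of level $r$ attach the weight
$$B=B_r=2\Lambda_r^{d-\alpha+3d\kappa}.$$
For $z=z(\xi,\eta)$ define
$$\tilde\nu=\sum_{\text{links }aa'}B(\delta_a+\delta_{a'})+\sum_e2B(\delta_{a_e^-}+\delta_{a_e^+}),$$
$$\tilde\mu_z=\sum_{\text{links }aa'}2B\,\delta_{(a+a')/2}+\sum_e\big[(2B-z_e)\delta_{a_e^-}+(2B+z_e)\delta_{a_e^+}\big].$$
These are positive measures of equal mass, and $\tilde\nu$ does not depend on $z$. Put
$$A=\sum_{\text{links }aa'}2B\,(|a-a'|/2)^p .$$

**Proposition 7.** For $\xi$ in the support of either prior, the optimal cost of transporting $\tilde\mu_z$ to $\tilde\nu$ with cost $|x-y|^p$ is exactly $A+\Phi(z)$. The total mass is at most $C_1\Lambda^d$ for a constant $C_1=C_1(d,p)$. If $p>1$, then $A\le C\Lambda^d$.

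*Proof.* Let $(j,u)$ be the tight pair from Proposition 5.

*Upper bound.* We first extend $j$ to a circulation on the graph of pins whose edges are the links and the pairs $a_e^-a_e^+$. In the drawing of a single edge $e$, send $j_e$ along every link.

In a copy of the template of step $r$, consider the level-$r$ wires with a given label. They are connected. Currents enter and leave them at face centres, and these currents balance because $j$ is a circulation. Route them along a spanning tree. By (8), each link carries at most $2q_r^d\Lambda_r^{d-\alpha+2d\kappa}\le B_r$.

Now define a transport plan. If a link carries current $f$ from $a$ to $a'$, send mass $B-f$ from its midpoint to $a$ and mass $B+f$ to $a'$. For each edge $e$, move the signed amount $j_e-z_e$ from $a_e^-$ to $a_e^+$ and leave the rest in place. This is possible because $|j_e|,|z_e|\le B/2$. It leaves mass $2B\pm j_e$ at $a_e^\pm$.

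Each pin receives its $\tilde\nu$-mass plus the net inflow of the circulation, which is zero. The cost is $A+\sum_e\ell_e|z_e-j_e|=A+\Phi(z)$, by (1).

*Lower bound.* Each atom in the formula for $\tilde\mu_z$ has a position $x$, a label $v$ and a radius $\rho$. The radius is half the link length for a midpoint, and zero for a pin.

Let $b$ be a pin with label $v'$. By (D3), $|x-b|=\rho+|y-b|$ for some $y\in Z_v$. By (D4),
$$|x-b|^p\ge\rho^p+\operatorname{dist}(v,v')\ge\rho^p+u(v)-u(v').\tag{10}$$
Integrating (10) against any transport plan shows that its cost is at least $A+\sum_ez_e\nabla u_e=A+\Phi(z)$.

*Mass and base cost.* At each level there are no more edges than links. By Lemma 6, the mass at level $r$ is at most
$$C(\Lambda/\Lambda_{r+1})^d\,q_r^{2d}\Lambda_r^{1/2}B_r\le C\Lambda^d\Lambda_r^{1/2-\alpha+4d\kappa}.$$
The contribution of level $r$ to $A$ is at most this bound times $\Lambda_r^{p/2}$. Since $\Lambda_{r+1}\ge2\Lambda_r$, the last two inequalities in (3) give both claims. ∎

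Add the same point mass, at one pin, to both measures so that their total mass is exactly $C_1\Lambda^d$. Both bounds in the proof are unchanged. Normalize the mass and rescale the cube to $[0,1]^d$. This gives probability measures $\mu_{\xi,\eta}$ and $\nu$ with
$$W_p^p(\mu_{\xi,\eta},\nu)=\frac{A+\Phi(z(\xi,\eta))}{C_1\Lambda^dL^p}.\tag{11}$$

## 6. Proof of the theorem

Given a large $n$, let $\Lambda$ be the least power of 2 with $C_1\Lambda^d\ge4n\Lambda_0$. Then $L\asymp\Lambda\asymp n^{1/d}$.

**Lemma 8.** Let $G$ be a functional and $\Delta>0$. Suppose that
$$(2\tau-1)\big(G(\mu_{\xi,0})-G(\mu_{\xi,1})\big)\ge\Delta$$
for $\tau\in\{0,1\}$ and all $\xi$ in the support of $\Pi^\tau$. Then every estimator of $G(\mu)$ from $n$ observations has expected absolute error at least $\Delta/20$ at some $\mu_{\xi,\eta}$.

*Proof.* Given $\xi$, consider two independent Poisson processes with intensities $2n\mu_{\xi,0}$ and $2n\mu_{\xi,1}$.

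Before normalization, each of the two measures is a known positive measure plus one unit atom for each leaf $e$. That atom is at $a_e^-$ if $\xi_e=0$ and at $a_e^+$ if $\xi_e=1$. The number of points it contributes to the two processes together is Poisson with mean $4n/(C_1\Lambda^d)\le1/\Lambda_0$, whatever the value of $\xi$. The bit $\xi_e$ is needed only when this number is nonzero.

So both processes can be simulated from the erased observation. By Proposition 5, the two error probabilities of any test of $\tau$ based on them sum to at least $9/10$.

Suppose an estimator has risk less than $\Delta/20$ at every $\mu_{\xi,\eta}$. With probability at least $9/10$, both processes have at least $n$ points. In that case apply the estimator to $n$ randomly chosen points of each, and declare $\tau=1$ when the first estimate is larger. By Markov's inequality, each estimate has error at least $\Delta/2$ with probability at most $1/10$. So the test errs with probability at most $3/10$ under each prior, a contradiction. ∎

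Since $\nu$ is fixed, observations from $\nu$ can be simulated. Lemma 8 therefore also bounds the two-sample risk.

**Part (b) for $p\le2$, and part (a) for $p=1$.** By (7) and (11), for every $p<d/2$ the functional $G=W_p^p(\cdot,\nu)$ satisfies the hypothesis of Lemma 8 with
$$\Delta=c\,n^{-p/d}(\log\log n)^{-80}.\tag{12}$$

**Part (a) for $p>1$.** Propositions 5 and 7 give
$$W_p^p(\mu_{\xi,\eta},\nu)\le Cn^{-p/d}.\tag{13}$$
For $0\le y<x$ we have $x-y\ge(x^p-y^p)/(px^{p-1})$. So by (12) and (13), Lemma 8 applies to $W_p(\cdot,\nu)$ with $\Delta=c\,n^{-1/d}(\log\log n)^{-80}$.

**Part (b) for $p>2$.** Here $d\ge5$, and we use the measures constructed for the exponent 2.

Let $h(v)=|v|^p$ and $a=(0,\frac12,0,\dots,0)$. The matrix $H=\frac12\nabla^2h(a)$ is diagonal and positive definite. Put $E=c_0H^{-1/2}$, with $c_0>0$ so small that $E[0,1]^d\subset[0,\frac12]^d$. Let $\mu'_{\xi,\eta}$ be the image of $\mu_{\xi,\eta}$ under $x\mapsto a+Ex$, and let $\nu'$ be the image of $\nu$ under $y\mapsto Ey$. Write
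$$h(a+Ev)=h(a)+\langle\nabla h(a),Ev\rangle+\psi(v).$$
The function $\psi$ is convex and nonnegative, and $\psi(v)=c_0^2|v|^2(1+O(|v|))$ near zero.

The linear term involves only the second coordinate. By (D2), the charges move mass only along the first axis. So the constant and linear terms contribute an amount $C_*$ that does not depend on $\xi$, $\eta$ or the coupling.

Put $\zeta^2=C\Lambda^{\alpha+d\kappa-2}$, which is at most $n^{-c}$ for large $n$. After rescaling, the plan in Proposition 7 moves mass by at most $\zeta$. Its $\psi$-cost is therefore at most $c_0^2(1+C\zeta)W_2^2(\mu_{\xi,\eta},\nu)$.

For the reverse bound, (9) shows that the rescaled right side of (10) is at most $\zeta^2$. It is therefore at most $\min(|x-b|^2,\zeta^2)$. Since $\psi$ is nondecreasing along rays from the origin,
$$\psi(v)\ge c_0^2(1-C\zeta)\min(|v|^2,\zeta^2).$$
Integrating as in Proposition 7, every coupling has $\psi$-cost at least $c_0^2(1-C\zeta)W_2^2(\mu_{\xi,\eta},\nu)$. With (13), this gives
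$$W_p^p(\mu'_{\xi,\eta},\nu')=C_*+c_0^2W_2^2(\mu_{\xi,\eta},\nu)+O(\zeta n^{-2/d}).$$
The error term is negligible compared with the gap (12) for the exponent 2. The map $x\mapsto a+Ex$ is known and invertible, so Lemma 8 applies with $\Delta=c\,n^{-2/d}(\log\log n)^{-80}$. ∎
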